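# Simple reductions of abelian varieties: a proof of the Murty–Patankar conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a geometrically simple abelian variety over a number field, with commutative geometric endomorphism ring. We prove that, after a finite extension of the base field, $A$ has geometrically simple reduction at a set of primes of density one. This was conjectured by Murty and Patankar, and was known in general only under the Mumford–Tate conjecture. We also determine how almost all reductions split for any abelian variety with connected monodromy.

## 1. Introduction

Let $A$ be an abelian variety over a number field $K$. Let $\rho_\ell$ be the representation of $\mathrm{Gal}_K$ on $V_\ell(A)$, and let $G_\ell$ be the Zariski closure of its image. We say that $A$ has *connected monodromy* if $G_\ell$ is connected. By Serre [S2], this condition is independent of $\ell$ and holds after a finite extension of $K$. "Almost all" means outside a set of natural density zero.

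**Conjecture** (Murty–Patankar [MP], as formulated in [Z1, Conjecture 1.1]). *Let $A$ be geometrically simple. After a finite extension of $K$, the set of primes $v$ at which the reduction $A_v$ is simple has a density. This density is $1$ if and only if $\mathrm{End}(A_{\bar K})$ is commutative.*

### Previous results

The noncommutative case is known by Achter [A1] and Zywina [Z1], and was sharpened by Florit [Fl]. For the commutative case, the following was known.

- Chavdarov [Ch] treated $\mathrm{End}(A_{\bar K})=\mathbb Z$ in dimension $2$, $6$ or odd. Murty and Patankar treated CM varieties. Achter [A1, A2] treated further families.
- Zywina [Z1] proved the conjecture for every $A$ satisfying the Mumford–Tate conjecture, which remains open.
- Murty and Zong [MZ] obtained partial results on the weaker question of positive density.
- Unconditionally, T. Hui [H] proved that for simple $A$ with connected monodromy, almost all Frobenius polynomials are the expected power of a *separable* polynomial.

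### New results

**Theorem A.** *Let $A/K$ have connected monodromy. Write $A\sim\prod A_i^{n_i}$ with the $A_i$ simple and pairwise non-isogenous. Let $E_i$ be the centre of $\mathrm{End}(A_i)\otimes\mathbb Q$, and let $m_i^2$ be the dimension of this algebra over $E_i$. Fix a number field $F$. Then for almost all $v$:*

1. *$A_v\sim\prod B_{i,v}^{m_in_i}$, where the $B_{i,v}$ are geometrically simple and pairwise geometrically non-isogenous.*
2. *The geometric endomorphism algebra of $B_{i,v}$ is a field $F_{i,v}\supset E_i$ of degree $2\dim A_i/m_i$.*
3. *Every field that embeds in both $F$ and $F_{i,v}$ embeds in $E_i$.*

**Corollary B.** *The Murty–Patankar conjecture is true.*

Indeed, for simple $A$ with connected monodromy, the density is $1$ if $m_1=1$ and $0$ otherwise. Theorem A also removes the Mumford–Tate hypothesis from [Z1, Theorems 1.2 and 1.4] and from Costa–Lombardo–Voight [CLV, Theorem 1.1].

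### Method

We start from the idea of Khare and Larsen [KL], which also appears in [H]. Most Frobenius elements generate a maximal torus, and by a theorem of Pink the weights of each irreducible constituent form a single Weyl orbit. We must turn this Weyl orbit into a Galois orbit.

The natural tool is a sieve over auxiliary primes $\ell$, as in [Ch, Z1]. But without the Mumford–Tate conjecture, there is no given matching between the simple factors of $G_\ell$ for different $\ell$; compare [LP1]. For example, a tensor product of five $2$-dimensional representations gives five discriminants. For odd $\ell$, two of them always agree in $\mathbb Q_\ell^\times/\mathbb Q_\ell^{\times2}$. So unlabelled local information cannot exclude that two agree globally.

We label the simple factors by Kummer characters, and compare the labels at different $\ell$ by Artin reciprocity. To prove that the labels are nontrivial, we use the Weil bounds as in work of Ogus [O] and Bogomolov–Zarhin [BZ] on ordinary primes. Spin representations also require a result on signed permutation groups (§4).

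## 2. Quoted results and a reduction

For $A$ with connected monodromy we use the following facts.

**(F1)** (Faltings [Fa].) The representation $V_\ell(A)$ is semisimple, with commutant $\mathrm{End}(A)\otimes\mathbb Q_\ell$. Consequently $G_\ell$ is reductive and $\mathrm{End}(A)=\mathrm{End}(A_{\bar K})$.

**(F2)** (Pink [P, Corollary 5.11].) The simple factors of $G_\ell$ have classical type. Every irreducible constituent of $V_\ell(A)\otimes\bar{\mathbb Q}_\ell$ is minuscule: its weights form one Weyl orbit and have multiplicity one.

**(F3)** (Serre [S1, Théorème 10], [LP2, Theorem 1.2].) Almost all Frobenius elements avoid any given proper closed conjugation-invariant subvariety of $G_\ell$. The rank of $G_\ell$ is independent of $\ell$. Call a prime $v$ of good reduction *regular* if its residue field is a prime field $\mathbb F_p$ and its Frobenius eigenvalues generate a free abelian group of this rank. Almost all $v$ are regular. For regular $v$ and every $\ell\neq p$, the element $\rho_\ell(\mathrm{Frob}_v)$ generates a Zariski dense subgroup of a maximal torus $T_v\subset G_\ell$.

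**(F4)** (Wintenberger [Win]; see also [Z2, Theorem 1.2].) For large $\ell$, the closure $\mathcal G_\ell$ of $G_\ell$ in $\mathrm{GL}(T_\ell A)$ is reductive over $\mathbb Z_\ell$. Moreover, $\rho_\ell(\mathrm{Gal}_K)$ contains the image of $\mathcal G_\ell^{\rm sc}(\mathbb Z_\ell)$, where $\mathcal G_\ell^{\rm sc}$ is the simply connected cover of the derived group.

**(F5)** (Serre [S2, no. 138].) If $K'$ is a sufficiently large finite extension of $K$, the image of $\mathrm{Gal}_{K'}$ under $\prod_{\ell\gg0}\rho_\ell$ is the product of the individual images.

Suppose that $A$ is simple, with invariants $E$ and $m$ as in Theorem A. By (F1),
$$V_\ell(A)\otimes\bar{\mathbb Q}_\ell=\bigoplus_{\xi:E\to\bar{\mathbb Q}_\ell}U_\xi^{\,m},$$
where the $U_\xi$ are irreducible and pairwise non-isomorphic. The characteristic polynomial of $\mathrm{Frob}_v$ on $U_\xi$ is $\xi(Q_v)$, for a monic $Q_v\in E[x]$ independent of $\ell$ and $\xi$. This follows from the same statement for $Q_v^m$, which is [R, Theorem 2.1.2]. Put $d=\deg Q_v$.

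**Theorem C.** *Let $A$ be simple with connected monodromy, and let $L_0\supset E$ be a number field. Then $Q_v$ is irreducible over $L_0$ for almost all $v$.*

*Proof that Theorem C implies Theorem A.* Let $v$ be regular for $A$, and put $P_i=N_{E_i/\mathbb Q}(Q_{i,v})$. As observed in [KL], non-isomorphic irreducible minuscule representations have no common weight. So $\prod P_i$ is separable, by (F1)–(F3).

By Theorem C, for almost all $v$ each $P_i$ is a power of an irreducible polynomial, and is therefore irreducible. The eigenvalues generate a torsion-free group, so $P_i\ne x^2-p$. Honda–Tate theory over $\mathbb F_p$ [Z1, Lemma 2.1] gives $A_v\sim\prod B_{i,v}^{m_in_i}$, where $B_{i,v}$ has Frobenius polynomial $P_i$. For every $k\geq1$, the $k$-th powers of the roots of $\prod P_i$ remain distinct. Tate's theorem now gives (1) and shows that $F_{i,v}=\mathbb Q(\alpha)$, for a root $\alpha$ of $Q_{i,v}$.

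Comparing degrees gives $\mathbb Q(\alpha)=E_i(\alpha)$, which proves (2). Take $L_0$ Galois over $\mathbb Q$ and containing $F$ and $E_i$. Irreducibility over $L_0$ gives $\mathbb Q(\alpha)\cap L_0=E_i$, which proves (3). ∎

The rest of the paper proves Theorem C. We regard number fields as subfields of $\bar{\mathbb Q}\subset\mathbb C$. From now on $v$ is regular and $p$ is its residue characteristic.

## 3. Factoring the set of eigenvalues

Let $R_v$ be the set of the $d$ roots of $Q_v$, and let $\Gamma_v$ be the group they generate. View $R_v$ inside the real vector space $\Gamma_v\otimes\mathbb R$, and let $X$ be the span of its differences.

There is a unique finest decomposition $X=\bigoplus X_j$ such that each edge of the convex hull of $R_v$ is parallel to some $X_j$. Indeed, two such decompositions are refined by their pairwise intersections. We call the indices $j$ the *factors* of $v$. A factor is an *axis* if $\dim X_j=1$, and is *large* otherwise.

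Let $\lambda:\bar{\mathbb Q}\to\bar{\mathbb Q}_\ell$ be an embedding, with $\ell\ne p$, and put $U_\lambda=U_{\lambda|E}$. Let $H_i$ run over the geometric simple factors of $G_\ell^{\rm sc}$ acting nontrivially on $U_\lambda$. Then $U_\lambda=\bigotimes U_i$, where $U_i$ is a minuscule representation of $H_i$. Let $\Omega_i$ be its set of weights.

Call $H_i$ *spin* if $U_i$ is the spin representation of $\mathrm{Spin}_{2n+1}$ for some $n\ge1$. This includes the standard representations of $\mathrm{SL}_2$ and $\mathrm{Sp}_4$. Otherwise call $H_i$ *large*.

**Lemma 3.1.** *Evaluation at $\mathrm{Frob}_v$ identifies $\prod\Omega_i$ affinely with $R_v$. Each large $H_i$ gives one large factor of $v$, and each spin $H_i$ of rank $n$ gives $n$ axes.*

*Proof.* Evaluation is injective on the characters of $T_v$, which gives the first claim. The edge directions of a product of polytopes are those of its factors. Spin weights form a cube.

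Conversely, suppose that the decomposition attached to $\Omega_i$ has several summands. The Weyl group acts irreducibly, so it permutes them transitively. Some reflection therefore moves a summand. That summand meets the reflecting hyperplane trivially, so all the summands are lines.

The normal cones at the vertices are then orthants, so $|\Omega_i|=2^n$, where $n$ is the rank. The minuscule dimensions in types $A,C,D$ are $\binom{n+1}{k}$, $2n$ and $2^{n-1}$. They equal $2^n$ only for $A_1=B_1$ and $C_2=B_2$. ∎

Thus $R_v$ is a product with one coordinate for each factor. Let $R\subset R_v$ be a fibre along which only coordinate $j$ varies. Two such fibres differ by multiplication by a scalar. Define
$$t_j=\Big(\sum_{\alpha\in R}\alpha\Big)\Big(\prod_{\alpha\in R}\alpha\Big)^{-1/|R|},$$
with any choice of root. The group $\mathrm{Gal}_E$ permutes the factors, and it permutes the $t_j$ up to $d$-th roots of unity.

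For an axis $k$ we have $R=\{\alpha,\alpha u_k\}$, and we write
$$y_k=t_k=u_k^{1/2}+u_k^{-1/2}.$$
The $u_k$ are multiplicatively independent, so the numbers $\pm y_k$ are distinct. They are real, since $|u_k|=1$. Hence the group generated by $\mathrm{Gal}_E$ and complex conjugation permutes the $\pm y_k$.

**Lemma 3.2.** *Let $L\supset E$ be a number field. For almost all $v$, all $t_j$ are nonzero and the following hold.*

*(a) If $J$ is a nonempty $\mathrm{Gal}_L$-stable set of factors, then $\prod_{j\in J}t_j\notin L$.*

*(b) If $j\ne j'$ are both fixed by $\mathrm{Gal}_L$, then $t_j/t_{j'}\notin L$.*

*Proof.* For any nonempty $J$, put $N_J=\prod_{j\in J}t_j\bar t_j$. This is the sum of the ratios $\alpha/\beta$, for $\alpha,\beta$ in a fibre along $J$. Its degree and all its complex conjugates are bounded independently of $v$. So if $N_J$ is an algebraic integer, it lies in a fixed finite set.

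Fix one $\lambda$ and conjugate $T_v$ to a fixed maximal torus. Then $N_J$ is the value at Frobenius of one of finitely many nonconstant regular functions on that torus. By (F3), for almost all $v$ no $N_J$ is an algebraic integer. In particular, $t_j\ne0$.

The ratios $\alpha/\beta$ are units away from $p$. So $\nu(N_J)<0$ for some valuation $\nu$ of $\bar{\mathbb Q}$ with $\nu(p)=1$. We may assume that $p$ is unramified in $L$. If $J$ is stable, then $N_J\in L$, and hence $\nu(N_J)\le-1$.

Consider the values of $\nu$ on a fibre along $j$. Let $w_j^-$ be their mean minus their minimum, and let $w_j^+$ be their maximum minus their mean. Since $0\le\nu\le1$ on $R_v$,
$$\nu(t_j)\ge-w_j^-,\qquad \nu(\bar t_j)\ge-w_j^+,\qquad \sum_{j\in J}(w_j^-+w_j^+)\le1.$$
Because $\nu(N_J)\le-1$, all these are equalities for $j\in J$. Also, $w_j^->0$ if and only if $w_j^+>0$. Therefore $-1<\nu(\prod_Jt_j)<0$, which proves (a).

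For (b), take $J=\{j,j'\}$. Each number $w_j^-+w_j^+=-\nu(t_j\bar t_j)$ is an integer, so one of the two is zero. Hence $\nu(t_j/t_{j'})=\pm\nu(t_jt_{j'})\notin\mathbb Z$. ∎

## 4. Signed permutation groups

This section is pure group theory. For a finite set $I$, let $\mathfrak B(I)$ be the group of permutations of the symbols $\pm y_k$, $k\in I$, that commute with negation. The *sign* of an element on an invariant subset $O\subset I$ is the factor by which it multiplies $\prod_{k\in O}y_k$.

Thus each cycle of the underlying permutation, including each fixed point, is positive or negative. The signed cycle type determines the conjugacy class. When an element is itself called a cycle, it fixes all $y_k$ outside that cycle. We write $s_k$ for the sign change at $k$, and $s_D=\prod_{k\in D}s_k$.

Fix a partition $I=I_1\sqcup\dots\sqcup I_r$ into *blocks* of sizes $n_i\geq1$, and a subset $M\subset\{1,\dots,r\}$. For an element of $\mathfrak B(I)\times\{\pm1\}^r$, write $\psi_1,\dots,\psi_r$ for its last coordinates. The element is *neutral* if all $\psi_i=1$. It *has mark $i$* if $\psi_i=-1$ and the other coordinates are $1$.

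Let $\mathcal W$ be the group of elements that preserve each $I_i$, have sign $\psi_i$ on $I_i$, and satisfy $\psi_i=1$ for $i\notin M$.

**Proposition 4.1.** *Let $G\subset\mathfrak B(I)\times\{\pm1\}^r$ be a subgroup such that, up to conjugation by $\mathfrak B(I)$:*

- **(U)** *every element of $G$ lies in $\mathcal W$;*
- **(L1)** *every element of $\mathcal W$ lies in $G$.*

*For $i\in M$, let $O_i$ be the set of $k$ such that $G$ contains $s_k$ with mark $i$.*

*(a) The $O_i$ are distinct $G$-orbits, and $|O_i|=n_i$.*

*(b) Suppose that $M\neq\{1,\dots,r\}$, and that the following also holds.*

- **(L2)** *Let $i\notin M$ with $n_i\ge3$ odd, and write $I_i=\{a,b\}\sqcup D$. Let $\tau$ be the ordinary transposition $(a\,b)$, let $\gamma$ be an ordinary cycle through all of $D$, and put $z=s_bs_D$, all taken neutral. For every $w\in\mathcal W$ trivial on $I_i$, the pair $(\tau\gamma w,\ z\gamma w)$ is simultaneously conjugate into $G$.*

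*Then there is a $G$-orbit on which every element of $G$ has sign $+1$.*

*Proof.* Put $n=\max n_i$. Condition (U) gives the following properties of elements of $G$.

- **(P1)** No cycle is longer than $n$, and a neutral element has no negative $n$-cycle.
- **(P2)** If a neutral element has exactly two negative cycles, their lengths sum to at most $n$.
- **(P3)** A neutral element has at least $r$ cycles. If it has exactly $r$, all are positive.

By (L1), there is a neutral $c\in G$ with exactly $r$ cycles. Applying (P3) to $cs_D$ gives:

- **(P4)** If $G$ contains $s_D$ as a neutral element, then $D$ meets each cycle of $c$, and hence each orbit, in an even number of points.

(a) The set $O_i$ is nonempty by (L1), and it is $G$-stable. By (P4) it lies in one cycle of $c$. So it equals that cycle and is an orbit. For $k\in O_i$, the element $cs_k$ has mark $i$ and has $r$ cycles, of which only $O_i$ is negative. By (U), $|O_i|=n_i$. If two of the $O_i$ met, $G$ would contain a non-neutral element acting trivially, contrary to (U).

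(b) We use induction on $r$. Let $J=\{i\in M:n_i=n\}$.

**Case 1: $J\neq\emptyset$.** Fix $i\in J$. For $1\le h\le n$, condition (L1) gives a negative $h$-cycle $g_h\in G$ with mark $i$. The support of $g_n$ is $O_i$, since otherwise $g_ns_k$ with $k\in O_i$ violates (P2). The support of each $g_h$ lies in $O_i$, since otherwise $g_hg_n$ violates (P1).

An $n$-cycle, an $(n-1)$-cycle and a transposition generate $S_n$. So $G$ contains $\mathfrak B(O_i)$, with $\psi_i$ equal to the sign and the other marks trivial. Hence
$$G=\prod_{i\in J}\mathfrak B(O_i)\times G_0,$$
where $G_0$ acts trivially on the $O_i$ with $i\in J$.

Let $g\in G_0$. For each $i$ with $\psi_i(g)=-1$, multiply $g$ by a negative $n$-cycle on $O_i$ if $i\in J$, and by one $s_k$ with $k\in O_i$ otherwise. The result is neutral. By (P1), $\psi_i(g)=1$ for all $i\in J$, and $g$ has no negative $n$-cycle.

We check the hypotheses for $G_0$ and the blocks outside $J$. For (U), multiply $g\in G_0$ by positive $n$-cycles on the $O_i$, $i\in J$. In the partition supplied by (U) for $G$, these cycles are whole blocks of size $n$ with $\psi=1$. After relabelling such blocks, they are the blocks indexed by $J$.

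For (L1) and (L2), extend the required element or pair by a fixed negative $n$-cycle on each $I_i$, $i\in J$, and conjugate it into $G$. Elements of $G_0$ have no negative $n$-cycles, so the added cycles go to the sets $O_i$, $i\in J$. The components in $G_0$ are then as required. Induction finishes this case.

**Case 2: $J=\emptyset$.** By (U), no element of $G$ has a negative $n$-cycle. If $n=1$, we are done.

If $n=2$, every element has square $1$, so $G$ is abelian. By (L1), it contains a positive transposition $\tau$. The support of $\tau$ is an orbit, on which each element acts as $\pm1$ or $\pm\tau$. All four have sign $+1$.

For $n\ge3$ we use the following construction. Let $x\in G$ be a neutral positive cycle. Join two supports of $G$-conjugates of $x$ when they meet. Let $T$ be the union of the supports in the connected component of $x$, and let $N$ be the group generated by the conjugates supported in $T$.

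The translates of $T$ partition an orbit. The group $N$ is neutral, is transitive on $T$, has sign $+1$ on $T$, and is normalised by the stabiliser of $T$. If $g\in G$ moves $T$ through exactly $k$ translates and $x'\in N$, then
$$\text{an $f$-cycle of $g^kx'$ on $T$ gives a $kf$-cycle of $gx'$.}\tag{4.1}$$

*Suppose that $n$ is odd.* By (L2) with $w=1$, we may assume that $G$ contains $\tau\gamma$ and $z\gamma$, with $|D|=n-2$. Since $\gamma$ has odd order and commutes with the involutions $\tau$ and $z$, all three lie in $G$. Apply the construction to $\tau$. Then $N$ induces $\mathrm{Sym}(T)$.

Assume that $T\cap D=\emptyset$. Multiply $z\gamma$ by an element of $N$ that is a single cycle on $T$. The product has exactly two negative cycles, $T$ and $D$. So $|T|=2$ by (P2). By (P4), $D$ lies in the orbit containing $T$. Since $|D|$ is odd, some translate $T'$ meets $D$ in exactly one point. The cycle $\gamma$ fixes the other point, so it preserves $T'$. Thus $|D|=1$ and $n=3$. Multiplying $z$ by positive transpositions on $T$ and $T'$ now violates (P2).

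So $T$ meets $D$. Since $\gamma$ fixes $a$, it preserves $T$. Hence $D\subset T$ and $|T|\ge n$. By (4.1) and (P1), $T$ is an orbit of size $n$. Every coset $gN$ contains an element that is an $n$-cycle on $T$, and this cycle is positive. So every $g$ has sign $+1$ on $T$.

*Suppose that $n\ge4$ is even.* For $n\ge8$, choose a prime $q$ with $n/2<q\le n-3$, by Bertrand's postulate. For $n=4,6$, take $q=n-1$.

By (L1), $G$ contains a neutral product of two negative cycles, on disjoint sets $D$ and $C$ of sizes $q$ and $n-q$. The numbers $2$, $q$, $n-q$ are pairwise coprime. Taking powers, we find that $G$ contains positive cycles $\gamma_D$, $\gamma_C$ and the element $z=s_Cs_D$.

Apply the construction to $\gamma_D$, and let $\bar N$ be the image of $N$ in $\mathrm{Sym}(T)$. A transitive group generated by cycles of prime length is primitive. By Jordan's theorems [Wie, 13.8 and 13.9], $\bar N$ is $(|T|-q+1)$-transitive, and it contains $\mathrm{Alt}(T)$ if $|T|\ge q+3$.

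By (P4), $C$ lies in the orbit containing $D$. Since $|C|<|T|$, the cycle $\gamma_C$ preserves every translate of $T$. So $C$ lies in one translate $T'$. Suppose that $T'\ne T$. Multiple transitivity gives a conjugate $\gamma'$ of $\gamma_D$ whose support contains $C$ and lies in $T'$. Then $\gamma_D\gamma'z$ has exactly two negative cycles, both of length $q$, contrary to (P2). Hence $T\supset C\cup D$.

If $|T|>n$, then either $\bar N\supset\mathrm{Alt}(T)$, or $|T|=n+1\in\{5,7\}$. In both cases $\bar N$ contains an $(n+1)$-cycle, contrary to (P1). So $T=C\cup D$. The group $\bar N$ is therefore $A_n$, or $\mathrm{PSL}_2(\mathbb F_5)$ acting on six points.

Its normaliser in $S_n$ is $S_n$ or $\mathrm{PGL}_2(\mathbb F_5)$, respectively. In both cases $\bar N$ is the even part of its normaliser, $\bar N$ contains an element of type $(n-1,1)$, and the odd coset contains an $n$-cycle. By (4.1) and (P1), $T$ is an orbit. As before, every $g$ inducing an odd permutation of $T$ has sign $+1$ on $T$.

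Such elements generate $G$ as soon as one exists. We claim that $c$ is one. Otherwise $c$ has at least two cycles on $T$, and some $c'\in cN$ has type $(n-1,1)$ on $T$. Both $c'$ and $c'z$ are neutral with at most $r$ cycles, but they have opposite signs at the fixed point in $T$. This contradicts (P3). ∎

## 5. Labelling the simple factors

Fix a regular prime $v_0$. Enlarge $L_0$ so that it is Galois over $\mathbb Q$ and contains $K$, $\mu_{4d}$ and all Frobenius eigenvalues at $v_0$.

An element $\sigma\in\mathrm{Gal}_{\mathbb Q}$ is a *Frobenius of* $\lambda:\bar{\mathbb Q}\to\bar{\mathbb Q}_\ell$ if $\lambda\sigma=\Phi\lambda$ for some lift $\Phi\in\mathrm{Gal}_{\mathbb Q_\ell}$ of arithmetic Frobenius. We carry out the constructions of this section separately in two settings.

| Setting | Coset $\mathfrak c_0\subset \mathrm{Gal}_{\mathbb Q}$ | Exponent $e$ | Relevant $H_i$ |
|---|---|---|---|
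| I | $\mathrm{Gal}_{L_0}$ | $d$ | large |
| II | (complex conjugation)$\cdot\mathrm{Gal}_{L_0}$ | $2$ | spin |

Consider $\lambda$ with $\ell$ large and with a Frobenius in $\mathfrak c_0$.

In setting I, the torus $T_{v_0}$ splits, so $G_\ell$ is split. In setting II, we have $\ell\equiv3\pmod4$. Complex conjugation inverts ratios of Frobenius eigenvalues, so $\mathrm{Gal}_{\mathbb Q_\ell}$ acts by $\pm1$ on the roots of $T_{v_0}$. Hence each $H_i$ is defined over $\mathbb Q_\ell$. The spin factors are unramified by (F4) and have no diagram automorphisms, so they are split.

In both settings, each relevant $H_i$ is split over $\mathbb Z_\ell$, and $\rho_\ell$ induces a map $\mathrm{Gal}_K\to H_i^{\rm ad}(\mathbb Z_\ell)$. We use $\lambda$ to identify $\mu_e$ with a subgroup of $\mathbb Z_\ell^\times$.

### The characters $\theta_i$

Lift $h\in H_i^{\rm ad}(\mathbb Z_\ell)$ to $\tilde h\in H_i(\mathbb Z_\ell^{\rm nr})$. Frobenius multiplies $\tilde h$ by a central element, which acts on $U_i$ by a scalar $\theta_i(h)\in\mu_e$.

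Since $\mu_e\subset\mathbb Z_\ell$, this scalar is independent of the lift and defines a character. The character factors through $H_i^{\rm ad}(\mathbb F_\ell)$ and kills the image of $H_i(\mathbb Z_\ell)$. For a spin factor it is the spinor norm, and its kernel is exactly that image. We also view $\theta_i$ as a character of $\mathrm{Gal}_K$.

Let $h$ be the image of $\mathrm{Frob}_v$, with $p\neq\ell$. Up to $\mu_e$, the trace of $\tilde h$ on $U_i$ is the product of the $\lambda(t_j)$ over the factors given by $H_i$. So every Frobenius $\sigma$ of $\lambda$ satisfies:
$$\sigma\text{ preserves the set }J_i\text{ of factors given by }H_i,\qquad \sigma\Big(\prod_{j\in J_i}t_j\Big)=\theta_i(\mathrm{Frob}_v)\prod_{j\in J_i}t_j.\tag{5.1}$$

Call $i$ *marked* if $\theta_i$ is ramified at some prime above $\ell$.

**Lemma 5.1.** *At each prime $w\mid\ell$ of $K$, at most one $\theta_i$ is ramified. Hence the images under $(\theta_i)_i$ of the inertia groups above $\ell$ generate a product $\prod\Theta_i$, where $\Theta_i\ne1$ exactly when $i$ is marked.*

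*Proof.* At $w$, the representation $V_\ell(A)$ is crystalline with Hodge–Tate weights $0,1$. Its Hodge–Tate cocharacter takes values in $G_\ell$. It projects nontrivially to at most one $H_i^{\rm ad}$, since otherwise it would have at least three weights on $\bigotimes U_i$.

For every other relevant $i$, the subrepresentation $\mathrm{Lie}\,H_i\subset\mathrm{End}\,V_\ell(A)$ is crystalline with all Hodge–Tate weights zero. It is therefore unramified. Since $H_i^{\rm ad}$ acts faithfully on it, $\theta_i$ is unramified at $w$. ∎

### Reciprocity

Fix a finite set $S$ of places of $K$, containing the infinite places and those of bad reduction, such that $\mathcal O_{K,S}$ is a principal ideal domain. Discard the $v$ in $S$. For each remaining $v$, choose a generator $\varpi_v$ of $v\mathcal O_{K,S}$. Artin reciprocity gives
$$\theta_i(\mathrm{Frob}_v)=c_i(v)\prod_{w\mid\ell}\theta_{i,w}(\varpi_v)^{-1},\qquad c_i(v)=\prod_{w\in S}\theta_{i,w}(\varpi_v)^{-1}.$$

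For $w\mid\ell$, the restriction of $\theta_{i,w}^{-1}$ to units is
$$x\longmapsto N_{K_w/\mathbb Q_\ell}(x)^{a_{iw}(\ell-1)/e}\bmod\ell$$
for a unique $0\le a_{iw}<e$. For an embedding $\iota:K\to\bar{\mathbb Q}$, put $a_{i\iota}=a_{iw}$, where $w$ is the prime induced by $\lambda\iota$. Set $b_i(v)=\prod_\iota\iota(\varpi_v)^{a_{i\iota}}\in L_0$, and define
$$\psi_{i,v}(\sigma)=c_i(v)\,\frac{\sigma\big(b_i(v)^{1/e}\big)}{b_i(v)^{1/e}}.$$
Then $\lambda(b_i(v))\in\mathbb Z_\ell^\times$, and
$$\theta_i(\mathrm{Frob}_v)=\psi_{i,v}(\sigma)\quad\text{for every Frobenius }\sigma\text{ of }\lambda.\tag{5.2}$$

Number the relevant factors for each $\lambda$. The *type* of $\lambda$ consists of their root systems and highest weights, the exponents $a_{i\iota}$, and the characters $\theta_{i,w}$ for $w\in S$. There are finitely many types. The type determines the functions $\psi_{i,v}$ and the set of marked indices.

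**Lemma 5.2.** *There are a type and a coset $\mathfrak c=\sigma_0\mathrm{Gal}_L\subset\mathfrak c_0$, with $L\supset L_0$ finite Galois over $\mathbb Q$, with the following property. Every nonempty open subset of $\mathfrak c$ contains Frobenius elements of embeddings $\lambda$ of that type, with $\ell$ arbitrarily large.*

*Proof.* Otherwise we could shrink $\mathfrak c_0$ once for each type, excluding that type for all large $\ell$. The resulting nonempty open set would contradict Chebotarev's theorem. ∎

Fix such a type and coset. Let $\Lambda$ be the set of $\lambda$ of this type with $\ell$ sufficiently large and with Frobenius elements in $\mathfrak c$. For each $v$, the Frobenius elements of the $\lambda\in\Lambda$ with $\ell\neq p$ are dense in $\mathfrak c$.

Kummer theory gives a character $\chi_{i,v}$ of $\mathrm{Gal}_L$, trivial when $i$ is unmarked, such that
$$\psi_{i,v}(\sigma h)=\psi_{i,v}(\sigma)\chi_{i,v}(h)\qquad(\sigma\in\mathfrak c,\ h\in\mathrm{Gal}_L).\tag{5.3}$$

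### The sieve

Choose a finite Galois extension $K'/K$ as in (F5). We require it to contain the maximal abelian extension of $K$ of exponent dividing $e$ that is unramified outside $S$, which is a finite extension. For $\lambda\in\Lambda$, after increasing the lower bound on $\ell$, the following hold.

- The group $\rho_\ell(\mathrm{Gal}_{K'})$ contains the image of $\mathcal G^{\rm sc}_\ell(\mathbb Z_\ell)$, by (F4) over $K'$.
- The image of $\mathrm{Gal}_{K'}$ under $(\theta_i)_i$ contains $\prod\Theta_i$, since $\ell$ is unramified in $K'$.
- Every unmarked $\theta_i$ is trivial on $\mathrm{Gal}_{K'}$.

Put $\mathcal A_\lambda=\prod H_i^{\rm ad}$. In setting I the product is over all $H_i$, and in setting II it is over the spin ones.

**Lemma 5.3.** *Let $Y$ be a coset of $\mathrm{Gal}_{K'}$ in $\mathrm{Gal}_K$. For each $\lambda\in\Lambda$, let $T_\lambda$ be a maximal torus of $\mathcal A_\lambda$ over $\mathbb F_\ell$, and let $h_\lambda\in T_\lambda(\mathbb F_\ell)$ lie in the image of $Y$.*

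*For almost all $v$ having a Frobenius element in $Y$, there is $\lambda\in\Lambda$ with $\ell\ne p$ for which the image of $\mathrm{Frob}_v$ in $\mathcal A_\lambda(\mathbb F_\ell)$ is conjugate to some*
$$h\in h_\lambda T_\lambda(\mathbb F_\ell)^e\quad\text{with}\quad\alpha(h)\ne\pm1\text{ for every root }\alpha.$$
*For this $\lambda$, Frobenius acts on the characters of the image of $T_v$ as it does on those of $T_\lambda$.*

*Proof.* Drop the subscript $\lambda$. Let $\mathcal A^+\subset\mathcal A(\mathbb F_\ell)$ be the image of the $\mathbb F_\ell$-points of the simply connected cover. The quotient $\mathcal A(\mathbb F_\ell)/\mathcal A^+$ is abelian of bounded order, and the image of $Y$ is a union of cosets of $\mathcal A^+$.

Let $e'$ be a fixed multiple of $e$ and of all these orders. The set $h_\lambda T(\mathbb F_\ell)^{e'}$ and its conjugates lie in the image of $Y$. This set makes up a proportion at least $e'^{-\dim T}$ of $T(\mathbb F_\ell)$. The conditions $\alpha(h)=\pm1$ remove a proportion $O(1/\ell)$.

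On the remaining $h$, the map $(g,h)\mapsto ghg^{-1}$ has fibres of size at most $|W|\,|T(\mathbb F_\ell)|$, where $W$ is the Weyl group. So the desired event has probability at least some $\delta>0$ on $Y$, independently of $\lambda$.

By (F5), events at distinct $\ell$ are independent. By Chebotarev's theorem, the $v$ that fail at $k$ chosen primes have density at most $(1-\delta)^k$. Let $k\to\infty$.

For the last claim, lift $T$ to a maximal torus $\mathcal T$ over $\mathbb Z_\ell$. The conjugation map $\mathcal A\times\mathcal T\to\mathcal A$ is smooth at $(1,h)$. By Hensel's lemma, every lift of $h$ is conjugate to a regular element of $\mathcal T(\mathbb Z_\ell)$. So the image of $T_v$ is conjugate to $\mathcal T_{\mathbb Q_\ell}$. ∎

## 6. The large factors

**Proposition 6.1.** *For almost all $v$ and each large factor $j$, some subgroup of $\mathrm{Gal}_{L_0}$ acts transitively on coordinate $j$ of $R_v$ and fixes all other coordinates.*

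*Proof.* We use setting I.

*Matching the factors.* By (5.1) and density, every element of $\mathfrak c$ fixes each large factor $j$. Hence so does $\mathrm{Gal}_L$. Put $\kappa_j(\sigma)=\sigma(t_j)/t_j\in\mu_d$. By Lemma 3.2, for almost all $v$ the $\kappa_j$ restrict to distinct nontrivial characters of $\mathrm{Gal}_L$.

By (5.1), (5.2) and density,
$$\sum_j\kappa_j=\sum_i\psi_{i,v}\quad\text{on }\mathfrak c.$$
The two sums have the same number of terms. By (5.3) and linear independence of characters, there is a bijection $i\mapsto j(i)$, depending on $v$ but not on $\lambda$, with
$$\kappa_{j(i)}=\psi_{i,v}\quad\text{on }\mathfrak c.$$
In particular, every $\chi_{i,v}$ is nontrivial. So every $i$ is marked.

*Producing Weyl elements.* Fix $i$, an element $w$ of the Weyl group $W_i$, and a coset $Y$. By Lemma 5.1, for each $\lambda$ some $x\in Y$ satisfies $\theta_{i'}(x)\ne\theta_i(x)$ for all $i'\ne i$.

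Take $T_\lambda$ of type $w$ in $H_i^{\rm ad}$ and split in every other factor. By Lang's theorem, $T_\lambda(\mathbb F_\ell)$ surjects onto $\mathcal A_\lambda(\mathbb F_\ell)/\mathcal A_\lambda^+$. Choose $h_\lambda$ in the class of $x$.

For almost all $v$ belonging to $Y$, Lemma 5.3 gives $\lambda$ whose Frobenius $\sigma$ acts as a conjugate of $w$ on the factor $j'$ given by $H_i$, and fixes every other coordinate. By (5.1), $j'$ is the only large factor with $\kappa_{j'}(\sigma)=\theta_i(\mathrm{Frob}_v)$. But
$$\kappa_{j(i)}(\sigma)=\psi_{i,v}(\sigma)=\theta_i(\mathrm{Frob}_v).$$
Therefore $j'=j(i)$.

There are finitely many triples $(i,w,Y)$. So for almost all $v$, the elements of $\mathrm{Gal}_{L_0}$ that move only coordinate $j(i)$ induce a group $P\subset\mathrm{Aut}(\Omega_i)$ containing an $\mathrm{Aut}(\Omega_i)$-conjugate of every element of $W_i$. Here $\mathrm{Aut}$ denotes linear automorphisms.

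*Transitivity.* Suppose first that $\Omega_i=\{\pm\epsilon_1,\dots,\pm\epsilon_n\}$ for a basis $\epsilon_k$. This covers the standard representations of $C_n$ and $D_n$, and the half-spin representations of $D_4$. Then $\mathrm{Aut}(\Omega_i)$ is the signed permutation group. The group $P$ contains an element permuting the $n$ lines cyclically, and an element negating some $\epsilon_k$. So $P$ is transitive.

The remaining cases are type $A_n$ with $n\ge2$, and the half-spin representations of $D_n$ with $n\ge5$. The finite group $\mathrm{Aut}(\Omega_i)$ contains $W_i$, so it preserves the $W_i$-invariant inner product. It therefore preserves the roots, which are the shortest nonzero differences of weights.

Hence $\mathrm{Aut}(\Omega_i)\subset W_i\times\{\pm1\}$ in type $A$, and $\mathrm{Aut}(\Omega_i)=W_i$ in the half-spin case. In both cases $P\cap W_i$ meets every conjugacy class of $W_i$. A proper subgroup of a finite group cannot do so. Thus $P\supset W_i$, which is transitive by (F2). ∎

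## 7. The axes

**Proposition 7.1.** *For almost all $v$, the group $\mathrm{Gal}_{L_0}$ acts transitively on the cube formed by the axis coordinates of $R_v$.*

*Proof.* We use setting II. Let $n_1,\dots,n_r$ be the ranks of the spin factors, and let $M$ be the set of marked indices. Number the axes of $v$ by the set $I$ of §4. Let $G_v$ be the image of the map
$$\mathfrak c\to\mathfrak B(I)\times\{\pm1\}^r,\qquad \sigma\mapsto\big(\sigma|_{\{\pm y_k\}},\ (\psi_{i,v}(\sigma))_i\big).$$
By (5.3), $G_v$ is a coset of a homomorphic image of $\mathrm{Gal}_L$. If it contains the identity, it equals that image.

Call a coset $Y$ *admissible* if $Y=\mathrm{Gal}_{K'}$, or if all indices are marked. The image of an admissible $Y$ in $\prod\mathrm{SO}_{2n_i+1}(\mathbb Z_\ell)$ is
$$\{(h_i):\theta_i(h_i)=1\text{ for all }i\notin M\}.\tag{7.1}$$
This follows from the three properties of $K'$. If $v$ belongs to an admissible coset, then $G_v$ satisfies (U), by (5.1), (5.2) and density.

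**Step 1: condition (L1).** Choose a partition of $n$, and a sign $\epsilon=\pm1$ for each part $f$. The corresponding maximal torus of $\mathrm{SO}_{2n+1}$ over $\mathbb F_\ell$ has group of points
$$\prod\mu_{\ell^f-\epsilon}(\bar{\mathbb F}_\ell).$$
A component $u$ contributes the eigenvalues $u^{\pm\ell^a}$ for $0\le a<f$.

Put $y=u^{1/2}+u^{-1/2}$. Then $y^{\ell^f}=y$ if $u$ is a square in $\mu_{\ell^f-\epsilon}$, and $y^{\ell^f}=-y$ otherwise. When no root takes the value $\pm1$, the numbers $\pm y_k$ of this factor are distinct modulo $\ell$, as are the $u_k^{\pm1}$. So Frobenius acts on the $\pm y_k$ with one $f$-cycle for each part, whose sign is the square class of $u$. The value of $\theta_i$ is the product of these signs.

By (7.1), every signed cycle type in $\mathcal W$ can be prescribed in this way. By Lemma 5.3 and (5.2), condition (L1) holds for almost all $v$ belonging to an admissible coset. In particular, $G_v$ is then a group.

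**Step 2: condition (L2) for a positive proportion of $v$.** Let $i\notin M$ with $n=n_i\ge3$ odd, and let $w\in\mathcal W$ be trivial on $I_i$. Choose $\lambda\in\Lambda$.

Let $\varrho^4=-\ell$. Let $\beta_3,\dots,\beta_n$ be the successive Frobenius conjugates of a unit generating the unramified extension of $\mathbb Q_\ell$ of degree $n-2$. Put
$$\eta_1=\varrho,\qquad\eta_2=\sqrt{-1}\,\varrho,\qquad\eta_k=\eta_1\eta_2\beta_k\quad(3\le k\le n).$$
Since $n-2$ is odd, the numbers $\pm\eta_k$ are distinct. Since $(\eta_1\eta_2)^2=\ell$, we have
$$\prod_k(X-\eta_k^2)\in\mathbb Z_\ell[X],\qquad\prod_k\eta_k=\ell^{(n-1)/2}\prod_k\beta_k\in\mathbb Z_\ell.$$

As $\ell\equiv3\pmod4$, every Frobenius lift negates $\sqrt{-1}$. As $X^4+\ell$ is Eisenstein, a Frobenius lift can send $\varrho$ to any of its conjugates. In the notation of (L2), with $a=1$ and $b=2$:

- a lift with $\varrho\mapsto\eta_2$ acts on the $\pm\eta_k$ as $\tau\gamma$;
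- a lift with $\varrho\mapsto\varrho$ acts on them as $z\gamma$.

The ring of class functions on $\mathrm{Spin}_{2n+1}$ is the polynomial ring on $\prod y_k$ and the first $n-1$ elementary symmetric functions of the $y_k^2$. Steinberg's cross-section [St, Theorems 1.4 and 7.9] is defined over $\mathbb Z$. It maps isomorphically onto this affine space over every algebraically closed field, and hence over $\mathbb Z_\ell$. So some element of $\mathrm{Spin}_{2n+1}(\mathbb Z_\ell)$ has $\{\pm y_k\}=\{\pm\eta_k\}$. By Krasner's lemma, all elements near its image in $\mathrm{SO}_{2n+1}(\mathbb Z_\ell)$ give the same Galois action.

In the other spin factors, prescribe the unramified action $w$ as in Step 1. By (7.1), these conditions define a nonempty open subset of the image of $\mathrm{Gal}_{K'}$. If $\mathrm{Frob}_v$ lies in this subset, the two Frobenius lifts above give the pair required in (L2). Their marks are correct by (5.2).

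Use a different $\ell$ for each of the finitely many pairs $(i,w)$. By (F5) and Chebotarev's theorem, (L2) holds on a set of positive density of primes $v$ split in $K'$.

**Step 3: all indices are marked.** Choose $v$ satisfying (U), (L1), (L2) and Lemma 3.2 for $L$. If some index were unmarked, Proposition 4.1(b) would give a $\mathrm{Gal}_L$-orbit $O$ of axes with $\prod_{k\in O}y_k\in L$. This contradicts Lemma 3.2(a).

So all indices are marked. This conclusion concerns the type alone, and not the chosen $v$. Every coset $Y$ is therefore admissible, and (U) and (L1) hold for almost all $v$. By Proposition 4.1(a), the sets $O_1,\dots,O_r$ are $\mathrm{Gal}_L$-orbits. They cover all the axes, since their sizes are $n_1,\dots,n_r$.

**Step 4: reflections of the cube.** Fix $i$. Apply Lemma 5.3 to the tori of Step 1, with all parts of size $1$. At one coordinate of the $i$-th factor, take $\epsilon=-1$ and $u$ a nonsquare. At all other coordinates, take $\epsilon=1$ and $u$ a square.

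For almost all $v$ we obtain $\sigma\in\mathfrak c$ that inverts exactly one $u_k$ and fixes the others. Its image in $G_v$ is $s_k$ with mark $i$, so $k\in O_i$. Taking $\epsilon=1$ everywhere gives $\sigma'\in\mathfrak c$ fixing every $u_k$.

Then $\sigma'^{-1}\sigma\in\mathrm{Gal}_L$ acts on the cube as the reflection in coordinate $k$. Conjugating gives the reflection in every coordinate of $O_i$. As $i$ varies, we obtain all coordinate reflections, and these generate a transitive group. ∎

**Proof of Theorem C.** For almost all $v$, Propositions 6.1 and 7.1 both apply. Let $\alpha,\beta\in R_v$. By Proposition 7.1, an element of $\mathrm{Gal}_{L_0}$ takes $\alpha$ to a root with the same axis coordinates as $\beta$. By Proposition 6.1, we can then correct the large coordinates one at a time, leaving all the others fixed.

Thus $\mathrm{Gal}_{L_0}$ is transitive on the $d$ distinct roots of $Q_v$, and $Q_v$ is irreducible over $L_0$. This proves Theorem C, and with it Theorem A and Corollary B. ∎
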